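\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newenvironment{restated}[1]{\par\medskip\noindent\textbf{#1.}\itshape}{\par\medskip}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\newcommand{\TT}{\mathbb T}
\newcommand{\Qp}{\overline{\mathbb Q}_p}
\newcommand{\SN}{\mathsf{SN}}
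\newcommand{\sn}{\mathsf{sn}}
\newcommand{\Map}{\mathsf{Map}}
\newcommand{\Conf}{\mathsf{Conf}}
\newcommand{\GL}{\mathrm{GL}}

\title{Integrality of Quantum Representations of Mapping Class Groups\\ via Harmonic Norms and Non-Semisimple String-Nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
For certain quantum groups, the quantum representations of mapping class groups are known to preserve lattices over rings of algebraic integers. We prove this for every modular fusion category and every surface. Without semisimplicity, we prove it for the composition factors of all Lyubashenko representations and of the string-net representations of all pivotal finite tensor categories over $\CC$. It follows that the Reshetikhin-Turaev invariant of any closed three-manifold, for any modular fusion category, is an algebraic integer.
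\end{abstract}

\tableofcontents

\section{Introduction and summary}

A modular category $\cA$ is a finite ribbon category with non-degenerate braiding. To a compact oriented surface $\Sigma$ with boundary labels $X_1,\dots,X_n\in\cA$ it assigns a finite-dimensional vector space $\mathfrak F_\cA(\Sigma;X_1,\dots,X_n)$ with a projective action of the mapping class group $\Map(\Sigma)$. The construction is due to Reshetikhin and Turaev if $\cA$ is semisimple \cite{Tur}, and to Lyubashenko in general \cite{Lyu}. M\"uller, Schweigert, Woike and Yang \cite{MSWY} found a geometric model for the Drinfeld center $Z(\cC)$ of a pivotal finite tensor category $\cC$. It is a space $\SN_\cC(\Sigma;X_1,\dots,X_n)$ of string-nets, on which diffeomorphisms act by moving graphs. In this article, all tensor categories are over $\CC$.

The formulae for these representations are full of denominators, and so are those for the associated invariants of three-manifolds. It is an old problem whether the denominators can be removed. For the invariants, this was shown for quantum groups at roots of unity of prime order by Murakami, Masbaum-Roberts, Masbaum-Wenzl and L\^e \cite{Mur,MR,MW,Le}, for $SU(2)$ and $SO(3)$ at all orders by Beliakova-Chen-L\^e \cite{BCL}, and for quantum groups and integral homology spheres by Habiro-L\^e \cite{HL}. Invariant lattices in the representations were constructed at prime order by Gilmer, Gilmer-Masbaum and Chen-L\^e \cite{Gil,GM,CL}. Homological models supply integral structures for affine Lie algebras in genus zero \cite{BFM} and for the small quantum group of $\mathfrak{sl}_2$ \cite{DRM}. Each of these results relies on a concrete description of the category.

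For an arbitrary modular fusion category, integrality is suggested by Ocneanu rigidity \cite{ENO} and Simpson's conjecture that rigid local systems are integral. Godfard \cite{God} has used Ocneanu rigidity to put Hodge structures on these representations. However, it is the category that is rigid. The integrality theorem of Esnault-Groechenig \cite{EG} asks for cohomological rigidity of an individual representation, which is not available in general. Beyond semisimplicity even this heuristic breaks down: finite tensor categories come in continuous families, so it is not clear that the traces are algebraic numbers at all.

\subsection*{The main result}
We prove integrality with no assumption on the category beyond finiteness. An \emph{algebraic unit} is an algebraic integer whose inverse is an algebraic integer. The first result concerns braid groups.

\begin{restated}{Theorem \ref{thmbraid}}
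In any braided finite tensor category, every pure braid acts on $X_1\otimes\dots\otimes X_n$, and every braid acts on $X^{\otimes n}$, with eigenvalues that are algebraic units.
\end{restated}

\noindent From this we deduce the statement for all surfaces.

\begin{restated}{Theorem \ref{thmmain}}
Let $\Sigma$ be a connected surface, and let $G\subset\GL(V)$ be one of the following groups:
\begin{itemize}
\item[(a)] the image of $\Map(\Sigma)$ on $V=\SN_\cC(\Sigma;X_1,\dots,X_n)$ for a pivotal finite tensor category $\cC$;
\item[(b)] the group of determinant one lifts of the projective action of $\Map(\Sigma)$ on $V=\mathfrak F_\cA(\Sigma;X_1,\dots,X_n)$ for a modular category $\cA$.
\end{itemize}
Then the eigenvalues of all elements of $G$ are algebraic units. The semisimplification of $V$ has a basis in which $G$ acts through $\GL_N(\cO_E)$, where $\cO_E$ is the ring of integers of a number field. If the representation is defined over $\overline\QQ$, in particular if the category is semisimple, then $V$ itself has such a basis.
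\end{restated}

To the best of our knowledge, both theorems are new already for fusion categories. The proof gives neither explicit lattices nor control of the field $E$.

\subsection*{The proof strategy}
We have to show that the representations are bounded with respect to every $p$-adic absolute value. Since the work of Gromov-Schoen \cite{GS}, it is known that a $p$-adic local system on an algebraic variety gives rise, through a harmonic map to a building, to holomorphic differentials $s_1,s_2,\dots$ whose vanishing implies boundedness. See \cite{Eys,Kli} for this method, and \cite{BDDM,DM,BBT} for the existence theorem on non-compact varieties that we need. Configuration spaces carry many such differentials, so the method says nothing about a single braid group representation.

The new idea is to use all numbers of strands at once. Let a point $x$ move in the complement of points $1/w_1,\dots,1/w_n$ labeled by objects $Y_1,\dots,Y_n$. We show in Section~\ref{secpoly} that the value of $s_k$ at $x=0$ is a polynomial in $w_1,\dots,w_n$ of degree $k$, no matter how large $n$ is. Setting $w_i=w_j$ tensors the labels. After a suitable weighting, setting $w_i=0$ replaces $Y_i$ by its Frobenius-Perron dimension. A polynomial of degree $k$ that is divisible by $k+1$ variables is zero. Hence $s_k$ vanishes on the $(k+1)$-st power of the ideal of virtual objects of dimension zero. In a finite tensor category this ideal equals its square, and the vanishing of $s_k$ follows (Section~\ref{secbraid}). The weighting is borrowed from Etingof's proof of Vafa's theorem \cite{Eti}, where it is applied to determinants.

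String-nets then take us to higher genus (Section~\ref{seccover}). A string-net for the wreath product $\cC^{\boxtimes3}\rtimes S_3$ lifts to a string-net for $\cC$ on a three-sheeted cover, and every mapping class is the lift of a braid \cite{Hil,MM}. The relation between permutation extensions and covers is familiar in the semisimple case \cite{BS}. The comparison theorem of \cite{MSWY} lets us apply Theorem~\ref{thmbraid} to the center of the wreath product, and it also lets us pass from string-nets to arbitrary modular categories.

\subsection*{The invariants of three-manifolds}
Let $\tau_\cA$ be the Reshetikhin-Turaev invariant, normalized by $\tau_\cA(\mathbb S^3)=1$.

\begin{restated}{Corollary \ref{corrt}}
For every modular fusion category $\cA$ and every closed connected oriented three-manifold $M$, the number $\tau_\cA(M)$ is an algebraic integer. So is $\dim(\cC)\,Z^{\mathrm{TV}}_\cC(M)$ for the Turaev-Viro invariant of any spherical fusion category $\cC$.
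\end{restated}

\noindent This includes the modular categories of all simple Lie algebras at all levels.

\subsection*{Finiteness statements}
The property F conjecture of Naidu-Rowell \cite{NR} predicts that a braided fusion category has finite braid group images exactly if its Frobenius-Perron dimension is an integer. We show that the images of braid groups and mapping class groups are finite whenever all Galois conjugates of the category are unitary (Corollary~\ref{corfinite}). This contains the results of Green-Nikshych \cite{GN} and Li-Ruan \cite{LR} on weakly group-theoretical categories. It reduces the finiteness half of the conjecture to the unitarity of fusion categories of integer dimension, which we do not prove. We also find that the quasitriangular Hopf algebras of a given dimension produce only finitely many systems of braid group characters (Corollary~\ref{corhopf}).

\section{The spectral differentials of a $p$-adic local system}\label{secspec}

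In this section, we recall how harmonic norms give rise to holomorphic differentials. We include proofs of a continuity and a uniqueness statement, because we will need them for limits of local systems, and such limits need not be semisimple.

Let $K$ be a finite extension of $\QQ_p$, with $|p|=1/p$, and let $V$ be a $K$-vector space of dimension $N$. The set $\cN(V)$ of ultrametric norms on $V$ is the extended Bruhat-Tits building of $\GL(V)$ \cite{GI}. Each basis $(e_i)$ defines an \emph{apartment}, which consists of the norms $\sum x_ie_i\mapsto\max_i|x_i|\exp(a_i)$ with $a\in\RR^N$. Any two norms $\alpha,\beta$ lie in a common apartment. We write $\delta(\alpha,\beta)\in\RR^N$ for the numbers $\log(\beta(e_i)/\alpha(e_i))$ in decreasing order.

The Euclidean length of $\delta$ makes $\cN(V)$ a proper $\mathrm{CAT}(0)$ space, on which $\GL(V)$ acts properly and cocompactly. Geodesics are straight lines in apartments, and we denote them by $(1-t)\alpha+t\beta$. Extension of $K$ and the direct sum map $\cN(V)\times\cN(V')\to\cN(V\oplus V')$ are isometric embeddings with closed convex image that send apartments to apartments.

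For decreasing vectors $a,b\in\RR^N$, write $a\prec b$ if $a_1+\dots+a_j\le b_1+\dots+b_j$ for all $j$, with equality for $j=N$. Then $a$ is a convex combination of permutations of $b$. Hence $|a|\le|b|$, with equality only if $a=b$. We have
\begin{align}
\delta(\alpha,\gamma)&\prec\delta(\alpha,\beta)+\delta(\beta,\gamma),\label{eqtriangle}\\
\delta\bigl(\tfrac12\alpha+\tfrac12\beta,\tfrac12\alpha'+\tfrac12\beta'\bigr)&\prec\tfrac12\delta(\alpha,\alpha')+\tfrac12\delta(\beta,\beta').\label{eqconvex}
\end{align}
Indeed, the first entry of $\delta(\alpha,\beta)$ is $\log\sup(\beta/\alpha)$, and the midpoint of $\alpha$ and $\beta$ is the largest norm bounded by $\sqrt{\alpha\beta}$. This gives both inequalities for $j=1$. For general $j$, apply this case to the induced norms on $\Lambda^jV$.

A \emph{norm on a local system} with fiber $V$ is a locally Lipschitz map from the universal cover of the base to $\cN(V)$ that is equivariant for the monodromy. It is \emph{flat} where it is locally constant. On a Riemann surface, a norm $u$ has a conformally invariant energy $\mathcal E(u)$, and $u$ is \emph{harmonic} if it minimizes energy locally. We use the following standard facts about harmonic maps from Riemann surfaces to $\cN(V)$.
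\begin{itemize}
\item[(H1)] The Lipschitz constant on a compact set is bounded in terms of the energy on a neighborhood \cite[Theorem~2.4.6]{KS93}.
\item[(H2)] Outside a closed set of Hausdorff dimension zero, the map takes values locally in one apartment \cite[Theorem~6.4]{GS}. We call such points \emph{regular}.
\item[(H3)] On a compact subsurface with non-empty boundary, a harmonic norm minimizes energy for its boundary values. This holds because its distance to the minimizer is subharmonic \cite[Section~2]{KS93}.
\item[(H4)] A locally uniform limit of harmonic maps with locally bounded energies is harmonic, and the energies on relatively compact disks converge \cite[Theorem~3.11]{KS97}.
\end{itemize}

Near a regular point $x$, the coordinates $u_1,\dots,u_N$ of $u$ are harmonic functions. For a tangent vector $\xi$, the vector
\[
\lambda_u(\xi):=\lim_{t\searrow0}\tfrac1t\,\delta\bigl(u(x),u(x+t\xi)\bigr)
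\]
is the decreasing rearrangement of the numbers $\operatorname{Re}\omega_i(\xi)$, where $\omega_i:=2\partial u_i$. Up to a constant, the energy density is the average of $|\lambda_u(\xi)|^2$ over unit vectors $\xi$. We define the \emph{spectral differentials}
\[
s_k(u):=\omega_1^k+\dots+\omega_N^k,\qquad k\ge1.
\]
Up to the factor $2^k$, this is the $(k,0)$-part of $\xi\mapsto\sum_i\lambda_u(\xi)_i^k$, so it is determined by $\lambda_u$. It is holomorphic and locally bounded on the regular set, and therefore extends holomorphically by (H2). By continuity, at every point the $s_k(u)$ are the power sums of an unordered $N$-tuple of covectors, which we still denote by $(\omega_i)$.

\begin{lemma}\label{lemcont}
In the situation of {\rm(H4)}, if $u^m\to u$, then $s_k(u^m)\to s_k(u)$ locally uniformly.
\end{lemma}

\begin{proof}
By (H1) and Montel's theorem, it suffices to treat a subsequence along which the unordered tuples $(\omega_i^m)$ converge locally uniformly to a continuous tuple $(\eta_i)$. Let $\mu(\xi)$ be the decreasing rearrangement of $(\operatorname{Re}\eta_i(\xi))$. Almost every point of a segment $\gamma$ is regular for $u^m$, and $u^m\circ\gamma$ is Lipschitz. Therefore \eqref{eqtriangle} gives
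\[
\delta\bigl(u^m(\gamma(0)),u^m(\gamma(1))\bigr)\prec\int_0^1\lambda_{u^m}(\dot\gamma)\,dt .
\]
Let $m\to\infty$, and then shrink $\gamma$ to a regular point of $u$. This yields $\lambda_u(\xi)\prec\mu(\xi)$. By (H4), the functions $|\lambda_u|^2$ and $|\mu|^2$ have the same integral over the unit tangent bundle of each small disk. Hence $\lambda_u=\mu$ almost everywhere, and $s_k(u)=\sum\eta_i^k$.
\end{proof}

By a \emph{curve} we mean a compact connected Riemann surface with a finite non-empty set of points removed.

\begin{lemma}\label{lemunique}
Let $u$ be a harmonic norm of finite energy on a local system $L$ over a curve. Then $u$ minimizes energy among all norms on $L$, and $s_k(u)$ depends only on the character of $L$.
\end{lemma}

\begin{proof}
\emph{Minimality.} Let $v$ be a norm of finite energy, and let $r$ be the distance between $u$ and $v$. Use cylindrical coordinates $(t,\vartheta)$ on the ends. Since $r$ has finite Dirichlet integral, $\int r^2d\vartheta=O(t)$. Let $\chi_T$ be the function equal to $2-\log t/\log T$ for $T\le t\le T^2$, to $0$ for $t\ge T^2$, and to $1$ elsewhere. Then $\int r^2|\nabla\chi_T|^2=O(1/\log T)$. The norm $v_T=(1-\chi_T)u+\chi_Tv$ agrees with $u$ outside a compact set, so $\mathcal E(u)\le\mathcal E(v_T)$ by (H3). By convexity of the distance, the energy density of $v_T$ on $\{t\ge T\}$ is at most a constant times $|\nabla u|^2+|\nabla v|^2+r^2|\nabla\chi_T|^2$. Thus $\mathcal E(v_T)\to\mathcal E(v)$, and $\mathcal E(u)\le\mathcal E(v)$.

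\emph{Independence of the norm.} Let $v$ be a second minimizer on $L$. The midpoint $h=\frac12u+\frac12v$ is a minimizer by convexity, hence harmonic. At points that are regular for all three norms, \eqref{eqconvex} gives $\lambda_h\prec\frac12(\lambda_u+\lambda_v)$, and therefore
\[
|\lambda_h|^2\le\tfrac12|\lambda_u|^2+\tfrac12|\lambda_v|^2-\tfrac14|\lambda_u-\lambda_v|^2 .
\]
The three energies agree, so $\lambda_u=\lambda_v$ almost everywhere. Hence $s_k(u)=s_k(v)$.

\emph{Passage to the semisimplification.} Let $L'\subset L$ be a local subsystem with fiber $V'\subset V$. For $\alpha\in\cN(V)$ and $s\ge0$, choose an $\alpha$-orthogonal complement $V''$ of $V'$ and put $\alpha_s=e^{-s}\alpha|_{V'}\oplus\alpha|_{V''}$. Any other complement is the graph of a map $g:V''\to V'$, and it is $\alpha_s$-orthogonal to $V'$ as soon as $e^{-s}\|g\|_\alpha\le1$. This has two consequences. First, $\alpha_s$ is independent of the choice of $V''$. Second, for any fixed splitting $V\cong V'\oplus V/V'$,
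\begin{equation}\label{eqsplit}
\alpha_s=e^{-s}\alpha|_{V'}\oplus\alpha_{V/V'}
\end{equation}
for all large $s$, uniformly for $\alpha$ in a compact set. Here $\alpha_{V/V'}$ is the quotient norm. In particular, two geodesic rays $\alpha_s$ and $\beta_s$ stay at bounded distance. Their distance is convex in $s$, so it does not increase.

It follows that $u_s$ is a norm on $L$ with $\mathcal E(u_s)\le\mathcal E(u)$. Thus $u_s$ is a minimizer, and $\lambda_{u_s}=\lambda_u$ almost everywhere. Rescaling the first summand preserves $\delta$ on $\cN(V')\times\cN(V/V')$. So \eqref{eqsplit}, applied on small disks, shows that $u|_{L'}\oplus u_{L/L'}$ is a harmonic norm on $L'\oplus L/L'$ with the same energy and spectral differentials as $u$. Repeating this step, we reach the semisimplification of $L$, which is determined by the character.
\end{proof}

An operator is \emph{quasi-unipotent} if its eigenvalues are roots of unity. A local system on an algebraic variety is \emph{quasi-unipotent at infinity} if its pullback to any algebraic curve has quasi-unipotent monodromy around the punctures. Our main analytic input is the following extension of the theory of Gromov-Schoen.

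\begin{theorem}[\cite{BDDM,DM,BBT}]\label{thmexist}
Let $\LL$ be a semisimple $\Qp$-local system on a smooth connected quasi-projective complex variety, quasi-unipotent at infinity. Then, over some finite extension $K$ of $\QQ_p$, it carries a norm $u$ with the following properties.
\begin{itemize}
\item[(i)] The restriction of $u$ to each smooth algebraic curve is harmonic of finite energy.
\item[(ii)] Outside a closed set of Hausdorff codimension at least two, $u$ takes values locally in an apartment and has pluriharmonic coordinates $u_i$. The symmetric differentials $\sum_i(2\partial u_i)^k$ extend holomorphically to the whole variety.
\end{itemize}
\end{theorem}

In \cite{BDDM,DM} the target is the building of the Zariski closure of the monodromy, which embeds equivariantly into $\cN(V)$ \cite{Lan}. The logarithmic energy growth proved there means finite energy on curves in our case, since a quasi-unipotent operator fixes a norm.

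\begin{definition}
Let $L$ be a $\Qp$-local system on a curve, quasi-unipotent at infinity. We set $s_k(L):=s_k(u)$, where $u$ is a harmonic norm of finite energy on the semisimplification of $L$.
\end{definition}

This is well-defined by Theorem~\ref{thmexist} and Lemma~\ref{lemunique}. Direct sums of harmonic norms are harmonic, so $s_k$ is additive on short exact sequences. If all $s_k(L)$ vanish, then $u$ is flat, and the semisimplification of $L$ has bounded monodromy.

\section{The polynomiality of spectral differentials on configuration spaces}\label{secpoly}

Let $\LL$ be a $\Qp$-local system on the space $\Conf_{n+1}(\CC)$ of tuples $(x,z_1,\dots,z_n)$ of distinct points, with $n\ge1$. We call $\LL$ \emph{admissible} if all Dehn twists in the pure braid group act quasi-unipotently. The braid traced out around a puncture of an algebraic curve is a product of powers of commuting Dehn twists, so an admissible $\LL$ is quasi-unipotent at infinity. Moving $x$ along a simple loop is a quotient of two commuting Dehn twists, so it also acts quasi-unipotently.

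For $w\in\CC^n$, put $w_0:=0$ and
\[
C_w:=\CC\setminus\{1/w_i : w_i\neq0\}.
\]
In the coordinate $1/x$, this is the curve $\mathbb P^1\setminus\{w_0,\dots,w_n\}$. We call $w$ \emph{generic} if $w_0,\dots,w_n$ are distinct, and a \emph{simple collision} if exactly one pair of them coincides.

For generic $w$, let $L_w$ be the restriction of $\LL$ to $C_w\times\{(1/w_1,\dots,1/w_n)\}$. For a simple collision $w^*$, remove small disks around the points $w^*_i\in\mathbb P^1$, restrict $L_w$ to the complement for a generic $w$ near $w^*$, and extend the result to $C_{w^*}$. This defines a local system $L_{w^*}$. Its isomorphism class does not depend on $w$, because the generic points near $w^*$ form a connected set. In both cases, we define a complex number $f_k(\LL;w)$ by
\[
s_k(L_w)\big|_{x=0}=f_k(\LL;w)\,dx^k .
\]

\begin{lemma}\label{lemcollision}
Let $\LL$ be admissible, and let $w^*$ be generic or a simple collision. If generic points $w^m$ converge to $w^*$, then $f_k(\LL;w^m)\to f_k(\LL;w^*)$.
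\end{lemma}

\begin{proof}
Only characters matter, so we may assume that $\LL$ is semisimple. Theorem~\ref{thmexist} provides harmonic norms $u^m$ of finite energy on $L_{w^m}$, all over the same field $K$.

We first bound their energies. Work in the coordinate $1/x$. Fix disjoint small disks around the distinct points among the $w_i^*$, and a generic configuration $w'$ near $w^*$. If there is a collision, let $\Delta$ be the disk that contains the colliding pair, and choose a smaller closed disk $\Delta'\subset\Delta$ that contains the corresponding two points of $w'$ in its interior. Choose a norm $v$ on $L_{w'}$ that is flat on the annulus $\Delta\setminus\Delta'$, near the two punctures in $\Delta'$, and on all the other punctured disks. Such a norm exists: the monodromy of each of these annuli fixes a norm, and local norms can be patched by geodesic interpolation. Its energy is finite.

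For large $m$, there is an isotopy of $\mathbb P^1$, supported in the chosen disks and fixing $w_0$, that carries $w'$ to $w^m$ and whose final map $h_m$ is complex affine on $\Delta'$. Parallel transport in $\LL$ gives $h_m^*L_{w^m}\cong L_{w'}$. The map $h_m$ is conformal wherever $v$ is not flat, so it carries $v$ to a norm on $L_{w^m}$ with the same energy. Lemma~\ref{lemunique} gives $\mathcal E(u^m)\le\mathcal E(v)$.

Now restrict $u^m$ to the complement of disks around the $w_i^*$ that contain the $w_i^m$ and whose radii tend to zero. We obtain harmonic maps on an exhaustion of the universal cover of $C_{w^*}$, equivariant for the monodromy $\rho$ of $L_{w^*}$. By cocompactness, there are $g_m\in\GL_N(K)$ such that the values of $g_mu^m$ at a base point stay in a compact set. By (H1) and the Arzel\`a-Ascoli theorem, any subsequence has a further subsequence along which $g_mu^m$ converges locally uniformly to a map $u$. Since the action is proper, we may also assume that $g_m\rho g_m^{-1}$ converges on a finite generating set. The limit is a representation $\rho'$ with the same character as $\rho$.

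The map $u$ is $\rho'$-equivariant. By (H4) it is harmonic, with energy at most $\mathcal E(v)$. Hence $s_k(u)=s_k(L_{w^*})$ by Lemma~\ref{lemunique}, and Lemma~\ref{lemcont} gives the convergence.
\end{proof}

\begin{proposition}\label{proppoly}
For admissible $\LL$, there is a homogeneous polynomial of degree $k$ on $\CC^n$ that agrees with $f_k(\LL;-)$ at all generic points and all simple collisions.
\end{proposition}

\begin{proof}
Again assume that $\LL$ is semisimple, and let $u$ be as in Theorem~\ref{thmexist}. Evaluate the $k$-th symmetric differential of $u$ on $\partial/\partial x$ at the point $(0,1/w_1,\dots,1/w_n)$. This gives a holomorphic function of the generic point $w$. By Fubini's theorem, for almost every $w$ the singular set of $u$ meets $C_w$ in a null set. For these $w$, the function equals $f_k(\LL;w)$. By Lemma~\ref{lemcollision}, it does so for all generic $w$.

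The same lemma and Riemann's extension theorem show that $f_k(\LL;-)$ is holomorphic also at the simple collisions. The remaining points form an algebraic subset of codimension at least two, so $f_k(\LL;-)$ extends to an entire function.

For $t\in\CC^\times$, the map $x\mapsto x/t$ is an isomorphism $C_w\to C_{tw}$. It identifies $L_w$ with $L_{tw}$, since $\CC^\times$ is connected and acts on $\Conf_{n+1}(\CC)$. Therefore $f_k(\LL;tw)=t^kf_k(\LL;w)$. An entire function with this property is a homogeneous polynomial of degree $k$.
\end{proof}

\section{The integrality of braid group representations}\label{secbraid}

Let $\cB$ be a braided finite tensor category, with unit $I$ and braiding $c$; we refer to \cite{EGNO} for the terminology. Denote the simple objects by $S_a$, their projective covers by $P_a$, and the Frobenius-Perron dimension by $d$. The \emph{eigenvalues} of an endomorphism of $M\in\cB$ are its eigenvalues on the morphism spaces $\cB(P_a,M)$. We need two known facts.
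\begin{itemize}
\item[(B1)] The double braidings $c_{Y,X}c_{X,Y}$ are quasi-unipotent \cite{Eti}.
\item[(B2)] The real Grothendieck ring $\mathrm{Gr}_\RR(\cB)$ contains an element $R$ with $d(R)=1$ and $yR=d(y)R$ for all $y$ \cite[Section~3.3]{EGNO}.
\end{itemize}

\begin{theorem}\label{thmbraid}
In any braided finite tensor category, every pure braid acts on $X_1\otimes\dots\otimes X_n$, and every braid acts on $X^{\otimes n}$, with eigenvalues that are algebraic units.
\end{theorem}

To prepare the proof, fix a prime $p$ and a field isomorphism $\iota:\CC\to\Qp$. We use $\iota$ only to regard the morphism spaces of $\cB$ as $\Qp$-vector spaces. The numbers $d(S_a)$ remain positive reals.

For objects $X,Y_1,\dots,Y_n$, the braiding defines a local system $\TT(X,Y_1,\dots,Y_n)$ of objects of $\cB$ on $\Conf_{n+1}(\CC)$. Its fiber at a real configuration is the tensor product of the labels in the order of the points. Put
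\[
\LL_a(X,Y_1,\dots,Y_n):=\cB\bigl(P_a,\TT(X,Y_1,\dots,Y_n)\bigr).
\]
A full twist of strands labeled $M_1,\dots,M_r$ is the product of the commuting double braidings of $M_1\otimes\dots\otimes M_{j-1}$ with $M_j$. Hence $\LL_a$ is admissible by (B1). For fixed $X$ and $k\ge1$, Proposition~\ref{proppoly} gives a homogeneous polynomial of degree $k$,
\[
\Phi(Y_1,\dots,Y_n):=\sum_a d(S_a)\,f_k\bigl(\LL_a(X,Y_1,\dots,Y_n);-\bigr)\ \in\ \CC[w_1,\dots,w_n].
\]
It is invariant under simultaneous permutations of the labels and the variables. It is additive on short exact sequences in each $Y_i$, because $\otimes$ and $\cB(P_a,-)$ are exact and the braiding is natural. We extend it multilinearly to $\mathrm{Gr}_\RR(\cB)$.

\begin{lemma}\label{lemrules}
For $n\ge2$ and $y_1,\dots,y_n\in\mathrm{Gr}_\RR(\cB)$,
\begin{align}
\Phi(y_1,y_2,\dots,y_n)(w_2,w_2,w_3,\dots,w_n)&=\Phi(y_1y_2,y_3,\dots,y_n)(w_2,\dots,w_n),\label{eqfuse}\\
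\Phi(y_1,\dots,y_n)(w_1,\dots,w_{n-1},0)&=d(y_n)\,\Phi(y_1,\dots,y_{n-1})(w_1,\dots,w_{n-1}).\label{eqforget}
\end{align}
\end{lemma}

\begin{proof}
It suffices to check both identities for objects $Y_i$ and at simple collisions. Suppose that $x$ stays outside a disk containing $z_1$ and $z_2$. By the hexagon axioms, its monodromy is the one obtained by replacing these two points with a single point labeled $Y_1\otimes Y_2$. This proves \eqref{eqfuse}.

At $w_n=0$, the point $x$ moves in a large disk that contains $z_1,\dots,z_{n-1}$, but not $z_n$. The resulting local system is the restriction of
\[
\cB\bigl(P_a,\TT(X,Y_1,\dots,Y_{n-1})\otimes Y_n\bigr).
\]
The functor $\cB(P_a,-\otimes Y_n)$ is exact, so it is represented by a projective object. Evaluation on $S_b$ shows that this object contains $P_b$ with multiplicity $[S_b\otimes Y_n:S_a]$. Now \eqref{eqforget} follows from $\sum_a[S_b\otimes Y_n:S_a]\,d(S_a)=d(S_b)d(Y_n)$.
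\end{proof}

\begin{proposition}\label{propbounded}
The restriction of $\LL_a(X,Y_1,\dots,Y_n)$ to any curve $\CC\setminus\{z_1,\dots,z_n\}$ on which only $x$ varies has a semisimplification with bounded monodromy.
\end{proposition}

\begin{proof}
Let $e=1-R$, with $R$ as in (B2). Then $d(e)=0$, and $ye=y$ whenever $d(y)=0$. Suppose that $d(y_1)=0$. By \eqref{eqforget} and symmetry, the polynomial
\[
\Phi(y_1,\underbrace{e,\dots,e}_{k},y_2,\dots,y_n)
\]
is divisible by each of its first $k+1$ variables. It has degree $k$, so it is zero. Applying \eqref{eqfuse} $k$ times, we get
\[
\Phi(y_1,y_2,\dots,y_n)=\Phi(y_1e^k,y_2,\dots,y_n)=0 .
\]
The same holds for each of the other arguments. Since $[Y_i]-d(Y_i)[I]$ has dimension zero, it follows that
\[
\Phi(Y_1,\dots,Y_n)=d(Y_1)\cdots d(Y_n)\,\Phi(I,\dots,I)=0 ,
\]
where the last equality holds because $\TT(X,I,\dots,I)$ is constant.

This is true for every $k\ge1$. After a translation, any given point of the curve is the point $x=0$. The covectors $\omega_{a,i}$ of the restriction of $\LL_a$ at that point therefore satisfy
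\[
\sum_a d(S_a)\sum_i\omega_{a,i}^k=0\qquad\text{for all }k\ge1 .
\]
Suppose that some $\omega_{a,i}$ is non-zero. Collecting equal values, we find distinct non-zero numbers $t_j$ and weights $m_j>0$ with $\sum_jm_jt_j^k=0$ for all $k\ge1$. This contradicts the invertibility of the Vandermonde matrix. Hence all spectral differentials of the restriction of each $\LL_a$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmbraid}]
Every braid has a pure power, so it suffices to treat the pure braid group $PB_n$ with $n\ge2$. Let $V$ be a composition factor of its representation $\cB(P_a,X_1\otimes\dots\otimes X_n)$. Let $U_i\subset PB_n$ be the kernel of forgetting the $i$-th strand. It is the fundamental group of a curve on which only the $i$-th point varies. Since $U_i$ is normal, it acts semisimply on $V$ by Clifford's theorem. By Proposition~\ref{propbounded}, its image is bounded.

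The normal subgroups $U_i$ generate $PB_n$, so $PB_n=U_1\cdots U_n$. Thus $PB_n$ has bounded image as well, and every eigenvalue $\lambda$ satisfies $|\iota(\lambda)|=1$.

This holds for all $p$ and $\iota$. If a complex number is transcendental, or algebraic but not integral, then some $\iota$ sends it to an element of absolute value greater than one. Hence $\lambda$ and $\lambda^{-1}$ are algebraic integers.
\end{proof}

\section{The string-net description of branched covers}\label{seccover}

We now reduce arbitrary surfaces to planar ones. All boundary circles are parametrized, and mapping classes fix them pointwise.

Let $\cC$ be a pivotal finite tensor category. The space $\sn_\cC(\Sigma;B)$ of \cite{MSWY} is spanned by graphs in $\Sigma$ with projective objects on the edges and morphisms at the vertices. The graphs meet every boundary circle and have the prescribed boundary value $B$. The relations come from evaluation in disks. We use the following results of \cite[Theorems~4.4, 5.9, 7.1 and~7.2]{MSWY}.
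\begin{itemize}
\item[(S1)] These spaces extend to a modular functor $\SN_\cC$ with labels in $Z(\cC)$, right exact in each label. A boundary circle carrying projective objects $Q_1,\dots,Q_j$ corresponds to the label $F(Q_1\otimes\dots\otimes Q_j)$, where $F$ is left adjoint to the forgetful functor $U:Z(\cC)\to\cC$.
\item[(S2)] In genus zero, the value on $X_1,\dots,X_n$ is $Z(\cC)(X_1\otimes\dots\otimes X_n,DI)^*$, where the duality $D$ is the rigid dual tensored with a fixed invertible object. Mapping classes act through the braiding and the balancing $\theta$ of $Z(\cC)$.
\item[(S3)] The modular functor $\SN_\cC$ is equivalent to the Lyubashenko modular functor of $Z(\cC)$.
\end{itemize}

Let $\cW=\cC^{\boxtimes3}\rtimes S_3$. This is the finite tensor category $\bigoplus_{\sigma\in S_3}\cC^{\boxtimes3}\sigma$ with product
\[
A\sigma\otimes A'\sigma'=(A\otimes\sigma(A'))\,\sigma\sigma',
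\]
where $S_3$ permutes the factors. It is pivotal, with evaluations and coevaluations taken factor by factor.

Let $S$ be a disk with holes, with one marked point on each boundary circle and a further base point on the outer circle. Let $\pi:\widetilde S\to S$ be a three-sheeted cover. For a projective object $Q\in\cC$, let $\widetilde B$ be the boundary value on $\widetilde S$ that has $Q$ at every preimage of a marked point.

\begin{lemma}\label{lemcover}
There are a boundary value $B$ on $S$, a direct summand $H\subset\sn_\cW(S;B)$, and a surjection $\Lambda:H\to\sn_\cC(\widetilde S;\widetilde B)$ with the following property. If $\beta\in\Map(S)$ has a lift $\widetilde\beta$ that fixes $\partial\widetilde S$ pointwise, then $\beta H=H$ and $\Lambda\beta=\widetilde\beta\Lambda$.
\end{lemma}

\begin{proof}
Choose a spine $\Gamma_0$ of $S$ with one leg ending at each marked point, so that the components of $S\setminus\Gamma_0$ are simply connected. Number the sheets of $\pi$ over each component. Crossing an edge then changes the numbering by a permutation. Let $B$ label the $j$-th marked point by $(Q\boxtimes Q\boxtimes Q)\sigma_j$, where $\sigma_j$ is the permutation at its leg.

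Call an object $(P_1\boxtimes P_2\boxtimes P_3)\sigma$ with projective $P_i$ \emph{elementary}. Elementary objects are closed under tensor products and duals, and every projective object of $\cW$ is a direct sum of them. So we may compute $\sn_\cW(S;B)$ with elementary labels only. Indeed, one decomposes the identity of each edge label through elementary objects and absorbs the maps into the adjacent vertices, as in \cite[Proposition~2.16]{MSWY}. The result does not depend on the decomposition, since morphisms slide along edges, and it is compatible with evaluation in disks.

Let $\Gamma$ be a graph with elementary labels. At a vertex with outgoing labels $(P^j_1\boxtimes P^j_2\boxtimes P^j_3)\tau_j$ for $j=1,\dots,r$, the space of morphisms is zero unless $\tau_1\cdots\tau_r=1$. In that case it is
\begin{equation}\label{eqvertex}
\bigotimes_{i=1}^3\cC\Bigl(I,\ P^1_i\otimes P^2_{\tau_1^{-1}(i)}\otimes\dots\otimes P^r_{(\tau_1\cdots\tau_{r-1})^{-1}(i)}\Bigr).
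\end{equation}
Suppose that this condition holds at all vertices. Take three copies of each component of $S\setminus\Gamma$ and glue them across the edges by the given permutations. We obtain an unbranched cover $S_\Gamma\to S$ whose fiber over the base point is numbered. The three lifts of an edge are labeled by its three objects of $\cC$, and the factors in \eqref{eqvertex} are the morphism spaces at the three lifts of the vertex. In this way, a labeling of the vertices of $\Gamma$ defines a string-net for $\cC$ on $S_\Gamma$.

Over a disk, the cover is trivial. Composition, tensor product and dualities in $\cW$ are all computed sheet by sheet. So evaluation in a disk leaves the cover unchanged and lifts to evaluation in the three disks above it. Consequently, $\sn_\cW(S;B)$ is graded by the monodromy homomorphism $\pi_1(S)\to S_3$ of $S_\Gamma$.

Let $H$ be the summand for the monodromy of $\pi$. For the graphs contributing to $H$, there is a unique isomorphism of covers $S_\Gamma\cong\widetilde S$ that respects the numbering at the base point. Lifting therefore defines $\Lambda$. A mapping class $\beta$ as in the statement preserves the monodromy of $\pi$, and the uniqueness of the isomorphism gives $\Lambda\beta=\widetilde\beta\Lambda$.

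Finally, $\pi^{-1}(\Gamma_0)$ is a spine of $\widetilde S$. Cut $\widetilde S$ into disks along the arcs dual to its internal edges. Excision \cite[Theorem~3.2 and Lemma~2.7]{MSWY} shows that the labelings of this spine span $\sn_\cC(\widetilde S;\widetilde B)$. By \eqref{eqvertex}, each of them is the lift of a labeling of $\Gamma_0$. Thus $\Lambda$ is surjective.
\end{proof}

We combine this with a theorem of Montesinos-Amilibia and Morton \cite{MM}, which goes back to Hilden \cite{Hil} for closed surfaces: \emph{a compact connected oriented surface with one boundary circle has a simple three-sheeted branched covering map onto a disk, such that each of its mapping classes is represented by the lift of a diffeomorphism of the disk that fixes the boundary and preserves the set of branch values.}

\begin{proposition}\label{propreduce}
Let $\Sigma$ be a connected surface with simple labels $X_1,\d,X_n\in Z(\cC)$, and let $\varphi\in\Map(\Sigma)$. Then there are $r\ge1$, a disk with holes $S$, a boundary value $B$ and $\beta\in\Map(S)$ such that the operator $\varphi^r$ on $\SN_\cC(\Sigma;X_1,\dots,X_n)$ is a subquotient of the operator $\beta$ on $\sn_\cW(S;B)$.
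\end{proposition}

\begin{proof}
We first treat $n=1$, with an arbitrary label $X$. Let $\pi$ be a branched cover of $\Sigma$ onto a disk as above. Let $S$ be the complement of small disks around the branch values, and put $\widetilde S=\pi^{-1}(S)$. A power of $\varphi$ is the lift of a pure braid, which we may take to be the identity on the small disks. The lift acts over these disks by deck transformations, so a further power $\varphi^r$ is the identity over them. It restricts to a lift $\widetilde\beta$ as in Lemma~\ref{lemcover}.

Choose a projective object $Q$ with epimorphisms onto $UX$ and onto $I$. Then $F(Q^{\otimes j})$ has epimorphisms onto $X$ and onto $I$ for every $j\ge1$. By (S1), and by gluing disks to the circles labeled $I$, we get a surjection
\[
\sn_\cC(\widetilde S;\widetilde B)\longrightarrow\SN_\cC(\widetilde S;X,I,\dots,I)\cong\SN_\cC(\Sigma;X)
\]
that intertwines $\widetilde\beta$ with $\varphi^r$. Lemma~\ref{lemcover} now settles this case.

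If $n=0$, represent $\varphi$ by a diffeomorphism that fixes a disk, remove the disk, and label the new circle by $I$.

If $n\ge2$, glue a sphere $\Sigma_0$ with $n+1$ holes to all boundary circles of $\Sigma$. This gives a surface $\Sigma'$ with one boundary circle, to which we extend $\varphi$ by the identity. By the gluing axiom, $\SN_\cC(\Sigma';X)\cong\SN_\cC(\Sigma;M)$ equivariantly, where $M\in Z(\cC)^{\boxtimes n}$ is the value of the cobordism $\Sigma_0$ on $X$. Gluing on cylinders and using (S2), we find
\[
\operatorname{Hom}(M,X_1\boxtimes\dots\boxtimes X_n)\cong Z(\cC)(X\otimes DX_1\otimes\dots\otimes DX_n,DI).
\]
This space is non-zero for $X=D(DX_1\otimes\dots\otimes DX_n)$. For this choice, $M$ surjects onto the simple object $X_1\boxtimes\dots\boxtimes X_n$. By right exactness, $\SN_\cC(\Sigma;X_1,\dots,X_n)$ is an equivariant quotient of $\SN_\cC(\Sigma';X)$, and we are back in the first case.
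\end{proof}

\section{The integrality theorem}

\begin{theorem}\label{thmmain}
Let $\Sigma$ be a connected surface, and let $G\subset\GL(V)$ be one of the following groups:
\begin{itemize}
\item[(a)] the image of $\Map(\Sigma)$ on $V=\SN_\cC(\Sigma;X_1,\dots,X_n)$ for a pivotal finite tensor category $\cC$;
\item[(b)] the group of determinant one lifts of the projective action of $\Map(\Sigma)$ on $V=\mathfrak F_\cA(\Sigma;X_1,\dots,X_n)$ for a modular category $\cA$.
\end{itemize}
Then the eigenvalues of all elements of $G$ are algebraic units. The semisimplification of $V$ has a basis in which $G$ acts through $\GL_N(\cO_E)$, where $\cO_E$ is the ring of integers of a number field. If the representation is defined over $\overline\QQ$, in particular if the category is semisimple, then $V$ itself has such a basis.
\end{theorem}

\begin{proof}
\emph{Eigenvalues in case} (a). We first observe that the balancing of $Z(\cW)$ is quasi-unipotent. Consider its values on simple objects, modulo roots of unity. By (B1) and the identity $\theta_{X\otimes Y}=c_{Y,X}c_{X,Y}(\theta_X\otimes\theta_Y)$, they form a finite multiplicatively closed subset of a torsion-free group. Hence they are trivial.

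A mapping class of a disk with holes $S$ is the product of a pure braid and of powers of the boundary twists, which are central. By (S2) and Theorem~\ref{thmbraid} for $Z(\cW)$, its eigenvalues on $\sn_\cW(S;B)$ are algebraic units. A root of an algebraic unit is an algebraic unit, so Proposition~\ref{propreduce} proves the claim for simple labels. By right exactness, every eigenvalue for arbitrary labels already occurs for some choice of composition factors of the labels.

\emph{Eigenvalues in case} (b). We have $Z(\cA)\simeq\cA\boxtimes\bar\cA$ as ribbon categories, where $\bar\cA$ carries the inverse braiding and balancing \cite{Shi}. Lyubashenko's construction takes Deligne products to tensor products. Hence (S3) gives an isomorphism of projective representations
\begin{equation}\label{eqdouble}
\SN_\cA(\Sigma;X_1\boxtimes I,\dots,X_n\boxtimes I)\cong V\otimes\mathfrak F_{\bar\cA}(\Sigma;I,\dots,I).
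\end{equation}
The second factor is non-zero, since it is dual to the space of morphisms to $I$ from a tensor power of the end $\int_XX\otimes X^\vee$, and this end surjects onto $I$. Let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of an element of $G$. By \eqref{eqdouble} and case (a), all ratios $\lambda_i/\lambda_j$ are algebraic units. The determinant is one, so $\lambda_i^N=\prod_j\lambda_i/\lambda_j$ is an algebraic unit. Therefore so is $\lambda_i$.

\emph{Lattices.} This step is standard, see \cite{Bas}. In both cases $G$ is finitely generated. An irreducible subquotient $\rho$ of $V$ has an algebraic character, so it is defined over a number field $E$. By Burnside's theorem, $\rho(G)$ contains a basis of the full matrix algebra. All traces are integral, so the $\cO_E$-span of $\rho(G)$ lies in the span of the dual basis for the trace form. It is thus an order and preserves a lattice. The lattice becomes free after a finite extension of $E$.

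If $V$ is defined over $\overline\QQ$, write it in block triangular form with integral diagonal blocks. Rescaling the blocks by successive powers of a sufficiently divisible integer clears the denominators in finitely many generators and their inverses. Finally, fusion categories, with their pivotal structures and braidings, are defined over $\overline\QQ$ \cite{ENO}.
\end{proof}

\section{Applications and examples}

\begin{corollary}\label{corrt}
For every modular fusion category $\cA$ and every closed connected oriented three-manifold $M$, the number $\tau_\cA(M)$ is an algebraic integer. So is $\dim(\cC)\,Z^{\mathrm{TV}}_\cC(M)$ for the Turaev-Viro invariant of any spherical fusion category $\cC$.
\end{corollary}

\begin{proof}
Let $\mathcal D$ be the chosen square root of $\dim(\cA)$, and let $Z$ be the Reshetikhin-Turaev field theory \cite{Tur}, so that $\tau_\cA=\mathcal D\,Z$. The twists and the anomaly of $\cA$ are roots of unity \cite[Section~8.18]{EGNO}. Mapping class groups are generated by Dehn twists. Hence the operators that $Z$ assigns to mapping classes have roots of unity as determinants. By Theorem~\ref{thmmain}, their traces are algebraic integers.

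The manifold $M$ has an open book decomposition with connected binding \cite{Mye}. Let $\Sigma$ be the page and $\varphi$ the monodromy. The mapping torus of $\varphi$ has boundary $\partial\Sigma\times\mathbb S^1$. If we fill it with a solid torus in which $\partial\Sigma$ bounds a disk and whose core is labeled $S_a$, then $Z$ gives the trace of $\varphi$ on $\mathfrak F_\cA(\Sigma;S_a)$. To obtain $M$, we use instead the empty solid torus in which the second factor bounds a disk. Its vector is the linear combination of the previous ones with the $S$-matrix entries $\dim(S_a)/\mathcal D$ as coefficients. Therefore
\[
\tau_\cA(M)=\zeta\sum_a\dim(S_a)\,\operatorname{tr}\bigl(\varphi\mid\mathfrak F_\cA(\Sigma;S_a)\bigr),
\]
where $\zeta$ is a power of the anomaly. The dimensions are eigenvalues of the fusion matrices, so the right hand side is an algebraic integer. The second claim follows from $\dim(\cC)Z^{\mathrm{TV}}_\cC=\tau_{Z(\cC)}$ \cite{TV}.
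\end{proof}

\begin{corollary}\label{corfinite}
Let $\cC$ be a fusion category all of whose Galois conjugates admit a unitary structure.
\begin{itemize}
\item[(i)] For any braiding on $\cC$, the braid groups have finite image on all $X^{\otimes n}$.
\item[(ii)] For any pivotal structure on $\cC$, the mapping class groups of connected surfaces have finite image on all string-net spaces.
\item[(iii)] For any modular structure on $\cC$, they have finite projective image on all Reshetikhin-Turaev spaces.
\end{itemize}
\end{corollary}

\begin{proof}
Every braiding on a unitary fusion category is unitary \cite{Gal}. By Theorem~\ref{thmbraid}, the eigenvalues of a braid are thus algebraic integers all of whose conjugates have modulus one. They are roots of unity by Kronecker's theorem. Since the operator is unitary, it has finite order. A finitely generated linear torsion group is finite by Schur's theorem. This proves (i).

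The hypothesis passes to $\cW$ and to $Z(\cW)$ \cite{Gal}. In this fusion category, braids act with finite order by (i), and so does the balancing. By Proposition~\ref{propreduce}, every mapping class acts with finite order for simple labels, and hence for all labels. Schur's theorem gives (ii), and \eqref{eqdouble} gives (iii).
\end{proof}

\begin{example}
Weakly group-theoretical fusion categories are closed under Galois conjugation and are unitary \cite{GHR}. Corollary~\ref{corfinite} therefore recovers the finiteness results of \cite{GN,LR}. Fusion categories of integer Frobenius-Perron dimension are closed under Galois conjugation as well. A counterexample to the finiteness half of the property F conjecture would thus produce a non-unitary fusion category of integer dimension.
\end{example}

Our last application is a weak substitute for Ocneanu rigidity that needs no semisimplicity.

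\begin{corollary}\label{corhopf}
For a finite-dimensional quasitriangular Hopf algebra $H$ over $\CC$, let $\chi^H_n$ be the character of the braid group on $H^{\otimes n}$. The sequence $(\chi^H_n)_{n\ge1}$ is constant in connected algebraic families. For each value of $\dim H$, only finitely many such sequences occur.
\end{corollary}

\begin{proof}
The structure constants of $H$, of its $R$-matrix and of the inverse $R$-matrix range over an affine variety. For each braid $b$, the value $\chi_n^H(b)$ is a regular function on this variety. It takes only countably many values by Theorem~\ref{thmbraid}. Hence it is constant on each of the finitely many connected components.
\end{proof}

\small
\begin{thebibliography}{MSWY23}

\bibitem[BBT24]{BBT} B.~Bakker, Y.~Brunebarbe, J.~Tsimerman. The linear Shafarevich conjecture for quasiprojective varieties and algebraicity of Shafarevich morphisms. arXiv:2408.16441.

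\bibitem[BS11]{BS} T.~Barmeier, C.~Schweigert. A geometric construction for permutation equivariant categories from modular functors. \emph{Transform. Groups} 16, 2011.

\bibitem[Bas80]{Bas} H.~Bass. Groups of integral representation type. \emph{Pacific J. Math.} 86, 1980.

\bibitem[BCL14]{BCL} A.~Beliakova, Q.~Chen, T.~L\^e. On the integrality of the Witten-Reshetikhin-Turaev 3-manifold invariants. \emph{Quantum Topol.} 5, 2014.

\bibitem[BFM23]{BFM} P.~Belkale, N.~Fakhruddin, S.~Mukhopadhyay. Motivic factorization of KZ local systems and deformations of representation and fusion rings. arXiv:2309.16993.

\bibitem[BDDM22]{BDDM} D.~Brotbek, G.~Daskalopoulos, Y.~Deng, C.~Mese. Pluriharmonic maps into buildings and symmetric differentials. arXiv:2206.11835.

\bibitem[CL05]{CL} Q.~Chen, T.~L\^e. Almost integral TQFTs from simple Lie algebras. \emph{Algebr. Geom. Topol.} 5, 2005.

\bibitem[DM24]{DM} Y.~Deng, C.~Mese. Existence and unicity of pluriharmonic maps to Euclidean buildings and applications. arXiv:2410.07871.

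\bibitem[DRM22]{DRM} M.~De~Renzi, J.~Martel. Homological model for quantum representations of mapping class groups. arXiv:2212.10940.

\bibitem[EG18]{EG} H.~Esnault, M.~Groechenig. Cohomologically rigid local systems and integrality. \emph{Selecta Math.} 24, 2018.

\bibitem[Eti02]{Eti} P.~Etingof. On Vafa's theorem for tensor categories. \emph{Math. Res. Lett.} 9, 2002.

\bibitem[EGNO15]{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych, V.~Ostrik. \emph{Tensor Categories}. Amer. Math. Soc., 2015.

\bibitem[ENO05]{ENO} P.~Etingof, D.~Nikshych, V.~Ostrik. On fusion categories. \emph{Ann. of Math.} 162, 2005.

\bibitem[Eys04]{Eys} P.~Eyssidieux. Sur la convexit\'e holomorphe des rev\^etements lin\'eaires r\'eductifs d'une vari\'et\'e projective alg\'ebrique complexe. \emph{Invent. Math.} 156, 2004.

\bibitem[Gal14]{Gal} C.~Galindo. On braided and ribbon unitary fusion categories. \emph{Canad. Math. Bull.} 57, 2014.

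\bibitem[GHR13]{GHR} C.~Galindo, S.-M.~Hong, E.~Rowell. Generalized and quasi-localizations of braid group representations. \emph{Int. Math. Res. Not.}, 2013.

\bibitem[Gil04]{Gil} P.~Gilmer. Integrality for TQFTs. \emph{Duke Math. J.} 125, 2004.

\bibitem[GM07]{GM} P.~Gilmer, G.~Masbaum. Integral lattices in TQFT. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 40, 2007.

\bibitem[God24]{God} P.~Godfard. Hodge structures on conformal blocks. arXiv:2406.07459.

\bibitem[GI63]{GI} O.~Goldman, N.~Iwahori. The space of $\mathfrak p$-adic norms. \emph{Acta Math.} 109, 1963.

\bibitem[GN21]{GN} J.~Green, D.~Nikshych. On the braid group representations coming from weakly group-theoretical braided fusion categories. \emph{J. Algebra Appl.} 20, 2021.

\bibitem[GS92]{GS} M.~Gromov, R.~Schoen. Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one. \emph{Publ. Math. IH\'ES} 76, 1992.

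\bibitem[HL16]{HL} K.~Habiro, T.~L\^e. Unified quantum invariants for integral homology spheres associated with simple Lie algebras. \emph{Geom. Topol.} 20, 2016.

\bibitem[Hil76]{Hil} H.~Hilden. Three-fold branched coverings of $S^3$. \emph{Amer. J. Math.} 98, 1976.

\bibitem[Kli13]{Kli} B.~Klingler. Symmetric differentials, K\"ahler groups and ball quotients. \emph{Invent. Math.} 192, 2013.

\bibitem[KS93]{KS93} N.~Korevaar, R.~Schoen. Sobolev spaces and harmonic maps for metric space targets. \emph{Comm. Anal. Geom.} 1, 1993.

\bibitem[KS97]{KS97} N.~Korevaar, R.~Schoen. Global existence theorems for harmonic maps to non-locally compact spaces. \emph{Comm. Anal. Geom.} 5, 1997.

\bibitem[Lan00]{Lan} E.~Landvogt. Some functorial properties of the Bruhat-Tits building. \emph{J. Reine Angew. Math.} 518, 2000.

\bibitem[Le03]{Le} T.~L\^e. Quantum invariants of 3-manifolds: integrality, splitting, and perturbative expansion. \emph{Topology Appl.} 127, 2003.

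\bibitem[LR26]{LR} E.~Li, Y.~Ruan. Generalized property F for weakly group-theoretical modular fusion categories. arXiv:2610.05177.

\bibitem[Lyu95]{Lyu} V.~Lyubashenko. Invariants of 3-manifolds and projective representations of mapping class groups via quantum groups at roots of unity. \emph{Comm. Math. Phys.} 172, 1995.

\bibitem[MR97]{MR} G.~Masbaum, J.~Roberts. A simple proof of integrality of quantum invariants at prime roots of unity. \emph{Math. Proc. Cambridge Philos. Soc.} 121, 1997.

\bibitem[MW98]{MW} G.~Masbaum, H.~Wenzl. Integral modular categories and integrality of quantum invariants at roots of unity of prime order. \emph{J. Reine Angew. Math.} 505, 1998.

\bibitem[MM91]{MM} J.~M.~Montesinos-Amilibia, H.~R.~Morton. Fibred links from closed braids. \emph{Proc. London Math. Soc.} 62, 1991.

\bibitem[MSWY23]{MSWY} L.~M\"uller, C.~Schweigert, L.~Woike, Y.~Yang. The Lyubashenko modular functor for Drinfeld centers via non-semisimple string-nets. arXiv:2312.14010.

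\bibitem[Mur94]{Mur} H.~Murakami. Quantum $SU(2)$-invariants dominate Casson's $SU(2)$-invariant. \emph{Math. Proc. Cambridge Philos. Soc.} 115, 1994.

\bibitem[Mye78]{Mye} R.~Myers. Open book decompositions of 3-manifolds. \emph{Proc. Amer. Math. Soc.} 72, 1978.

\bibitem[NR11]{NR} D.~Naidu, E.~Rowell. A finiteness property for braided fusion categories. \emph{Algebr. Represent. Theory} 14, 2011.

\bibitem[Shi19]{Shi} K.~Shimizu. Non-degeneracy conditions for braided finite tensor categories. \emph{Adv. Math.} 355, 2019.

\bibitem[Tur94]{Tur} V.~Turaev. \emph{Quantum Invariants of Knots and 3-Manifolds}. De Gruyter, 1994.

\bibitem[TV17]{TV} V.~Turaev, A.~Virelizier. \emph{Monoidal Categories and Topological Field Theory}. Birkh\"auser, 2017.

\end{thebibliography}

\end{document}
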